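\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}
\title[$\Q$-acyclic varieties of general type]{Birational type of $\Q$-acyclic varieties.\\ Examples of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

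\begin{abstract}
A complex variety is $\Q$-acyclic if it has the rational homology of a point. Smooth $\Q$-acyclic surfaces are rational, and normal ones are birationally ruled. We show that both facts are special to surfaces. A smooth affine $\Q$-acyclic variety may fail to be stably rational from dimension $3$ on, may fail to be uniruled from dimension $4$ on, and may be birational to a projective manifold of general type from dimension $22$ on. If quotient singularities are allowed, there are contractible affine varieties of general type.
\end{abstract}

\maketitle

The ground field is $\C$ throughout.

\section{Main results}

A variety $X$ is \emph{$\Q$-acyclic} if $H_i(X,\Q)=0$ for all $i>0$. Normal $\Q$-acyclic surfaces are called $\Q$-homology planes, and their birational type is severely restricted. Answering a question of Van de Ven, Gurjar and Shastri \cite{GS} proved that smooth $\Z$-acyclic surfaces are rational. Gurjar, Pradeep and Shastri \cite{GPS} extended this to all $\Q$-homology planes with at most quotient singularities. Palka \cite[Theorem 1.1]{Palka} removed the assumption on singularities: every $\Q$-homology plane is birationally ruled, although it may be non-rational.

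It is natural to ask what remains of this in higher dimension. For smooth contractible varieties, rationality is asked for in \cite[7.2]{Za} and \cite{AO}, and rational connectedness by Campana (see \cite{Ag}); for recent work on threefolds see \cite{LR}. The weakest conclusion of this kind is uniruledness. We show that under the hypothesis of \cite{GPS} and \cite{Palka}, that is, $\Q$-acyclicity, even uniruledness fails, and in the strongest way.

By $\kappa(X)$ we always mean the Kodaira dimension of a smooth projective variety birational to $X$, \emph{not} the logarithmic Kodaira dimension. We say that $X$ is \emph{of general type} if $\kappa(X)=\dim X$. A variety with $\kappa\geq 0$ is not uniruled.

\begin{theorem}\label{thm:main1}\
\begin{enumerate}[(1)]
\item For every $n\geq 4$ there is a smooth affine $\Q$-acyclic variety of dimension $n$ which is not uniruled.
\item For every $n\geq 22$ there is a smooth affine $\Q$-acyclic variety of dimension $n$ which is of general type.
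\item For every $n\geq 3$ there is a smooth affine $\Q$-acyclic variety of dimension $n$ with nonzero unramified Brauer group. In particular, it is not stably rational.
\end{enumerate}
\end{theorem}

By (3) and \cite{GPS}, all smooth $\Q$-acyclic varieties of dimension $n$ are rational if and only if $n\leq 2$. The fourfold in (1) is easy to describe. It is the quotient of the fourth power of the curve $u^3+v^3=1$ by a free action of $(\Z/3)^4$, and its reduced integral homology is a finite $3$-group.

With mild singularities, non-uniruled examples appear already in dimension three, and in high dimension one can achieve contractibility.

\begin{theorem}\label{thm:main2}\
\begin{enumerate}[(1)]
\item There is a normal affine $\Q$-acyclic threefold with isolated quotient singularities and with $\kappa=0$.
\item There is a contractible normal affine variety of general type with only abelian quotient singularities.
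\end{enumerate}
\end{theorem}

To our knowledge, no non-uniruled $\Q$-acyclic variety has been described before. We do not decide whether a variety which is both smooth and contractible has to be uniruled, nor whether a smooth $\Q$-acyclic threefold has to be. We do not claim that the bound $22$ is optimal.

The closest earlier constructions concern compact varieties. Following an example of Ein and Lazarsfeld \cite[1.13]{EL}, Debarre, Jiang and Lahoz \cite{DJL} use finite quotients of products of curves to obtain varieties of general type with the rational cohomology of a torus. Their examples are singular, and Sawin's appendix to \cite{DJL} shows that they have to be. Theorem \ref{thm:main1}(2) shows that there is no such obstruction when the torus is replaced by affine space. The cyclic pattern of our group action on cubic curves is similar to the one familiar from flat rational homology spheres, the Hantzsche--Wendt manifolds (cf. \cite{MR}). The auxiliary surface used for \ref{thm:main1}(2) comes from the cutting of cycles of tom Dieck and Petrie \cite{tDP}. The Brauer group obstruction in \ref{thm:main1}(3) is that of Artin and Mumford \cite{AM}, and we compute it by the method of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}.

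Here is the plan. Section \ref{sec:prelim} contains a relative form of the Reid--Tai criterion and a way of raising the dimension of an example. In section \ref{sec:smooth} we prove \ref{thm:main1}(1)--(2). Both constructions start with a product of affine varieties and a group acting on it freely, so freely that the quotient has Euler characteristic $1$. The group is chosen so that an element moving one factor also moves the others. This keeps the quotient singularities at infinity from destroying pluricanonical forms. The irrational threefold is constructed in section \ref{sec:threefold}, and the contractible variety in section \ref{sec:contractible}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Finite quotients}

If a finite group $G$ acts on an affine variety $Z$ and $k$ is a field in which $|G|$ is invertible, then $H^*(Z/G,k)=H^*(Z,k)^G$. If $Z$ is smooth and the action is free, then $Z/G$ is smooth and $\chi(Z/G)=\chi(Z)/|G|$. Cohomology has rational coefficients unless indicated otherwise.

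\subsection{Pluricanonical forms}

Valuations in this subsection are divisorial, with value group $\Z$. For a nonzero rational $m$-canonical form $\eta$ and a valuation $\nu$ put
$$\delta_\nu(\eta)=1+\tfrac1m\ord_\nu\eta .$$
Then $\eta$ is regular on a smooth projective model if and only if $\delta_\nu(\eta)\geq 1$ for all $\nu$. Such forms generate the canonical ring $R(\cdot)$ of the function field.

We use two standard facts. First, suppose $\nu$ lies over a valuation $\nu'$ in a finite extension of function fields, with ramification index $e$. Then for a form $\eta$ coming from the smaller field
\begin{equation}\label{eq:hurwitz}
\delta_\nu(\eta)=e\,\delta_{\nu'}(\eta).
\end{equation}
For a Galois extension, $e$ is the order of the inertia group $I_\nu$, which is cyclic.

Second, let $x_1,\dots,x_n$ be local coordinates on a smooth variety at a point of the center of $\nu$. Suppose that near this point $\eta$ is a regular multiple of $\prod x_i^{mb_i}\,(\bigwedge dx_i/x_i)^{\otimes m}$. Since logarithmic forms have at most simple poles along any valuation,
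\begin{equation}\label{eq:lc}
\delta_\nu(\eta)\geq \sum b_i\,\nu(x_i).
\end{equation}
For a regular form one can take all $b_i$ equal to $1$.

Let $h$ be an automorphism of finite order of a smooth variety, fixing a point $z$. Write its eigenvalues on the cotangent space at $z$ as $\exp(2\pi i r_j)$ with $0\leq r_j<1$. The \emph{age} of $h$ at $z$ is $\sum r_j$. For $N=\{1\}$ the next lemma is the Reid--Tai criterion (cf. \cite{KL}).

\begin{lemma}\label{lem:age}
Let a finite group $G$ act faithfully on a smooth projective variety $Z$, and let $N$ be a normal subgroup. If each element of $G\setminus N$ has age at least $1$ at each of its fixed points, then $\kappa(Z/G)=\kappa(Z/N)$.
\end{lemma}

\begin{proof}
A ring is integral over its ring of invariants, so it suffices to prove that $R(Z/G)=R(Z/N)^G$. The inclusion $\subseteq$ is clear. Let $\eta\in R(Z/N)^G$ be homogeneous and let $\nu$ be a valuation of $\C(Z)$. By \eqref{eq:hurwitz} we need $\delta_\nu(\eta)\geq e$, where $e=|I_\nu|$. If $I_\nu\subseteq N$, this holds because $\eta\in R(Z/N)$.

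Otherwise let $h$ be the generator of $I_\nu$ acting on $\mathfrak m_\nu/\mathfrak m_\nu^2$ by $\exp(2\pi i/e)$. Then $h\notin N$, and $h$ fixes the center of $\nu$ pointwise. At a point of the center choose local coordinates $x_j$ which are eigenfunctions of $h$. Since $h$ acts trivially on the residue field of $\nu$, the eigenvalue of $x_j$ is $\exp(2\pi i\,\nu(x_j)/e)$. The form $\eta$ is regular on $Z$, so \eqref{eq:lc} gives $\delta_\nu(\eta)\geq\sum\nu(x_j)\geq e\cdot\operatorname{age}(h)\geq e$.
\end{proof}

\subsection{Raising the dimension}

Products with affine spaces are uniruled, so we use twisted products. Their degenerate fibers are filled in by a weighted deformation to the normal cone.

\begin{lemma}\label{lem:twist}
Let $F$ be a smooth affine $\Q$-acyclic variety with $\kappa(F)\geq0$. Assume that $F$ has an automorphism $\sigma$ of prime order $p$ with a fixed point. Then for every $k\geq1$ there is a smooth affine $\Q$-acyclic variety $X$ with $\dim X=\dim F+k$ and $\kappa(X)\geq\kappa(F)+k$.
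\end{lemma}

\begin{proof}
Let $n=\dim F$, $A=\C[F]$, $\zeta=\exp(2\pi i/p)$, and let $o$ be a fixed point. Choose local coordinates $y_1,\dots,y_n\in A$ at $o$ with $\sigma^*y_i=\zeta^{a_i}y_i$, where $1\leq a_i\leq p$. Give $y_i$ the weight $a_i$. Let $I_j\subseteq A$ be the ideal of functions whose Taylor series at $o$ has weighted order at least $j$. The algebra
$$\mathcal R=\bigoplus_{j\in\Z}I_js^{-j}\subseteq A[s,s^{-1}]$$
is generated over $A$ by $s$, the $y_i/s^{a_i}$ and the $z/s$, where $z$ runs through generators of the maximal ideal of $o$. The quotient $\mathcal R/(s)$ is the polynomial ring in the classes of $y_i/s^{a_i}$.

Extend $\sigma^*$ to $\mathcal R$ by $s\mapsto\zeta s$. It acts on $s^i\mathcal R/s^{i+1}\mathcal R$ as multiplication by $\zeta^i$, so $\mathcal R^\sigma/(s^p)\cong\mathcal R/(s)$. Thus the flat morphism $s^p\colon\Spec\mathcal R^\sigma\to\C^1$ has fiber $\C^n$ over $0$ and fiber $F$ over every other point. In particular it is smooth.

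Let $f$ be a polynomial on $\C^k$ defining a smooth hypersurface $\Theta\subseteq\PP^k$ of degree $p(k+2)$. Let $\pi\colon X\to\C^k$ be the pullback of the above family by $f$. Then $X$ is smooth and affine. The fibers of $\pi$ are smooth and $\Q$-acyclic, so $R^i\pi_!\Q=0$ for $i\neq 2n$, and the trace map $R^{2n}\pi_!\Q\to\Q$ is an isomorphism. Hence $H^i_c(X)=H^{i-2n}_c(\C^k)$, and $X$ is $\Q$-acyclic by Poincar\'e duality.

Let $B\to\PP^k$ be the cyclic cover $s^p=f$, and let $\Theta'\subseteq B$ be the reduced preimage of $\Theta$. Let $\ov F$ be a $\sigma$-equivariant smooth projective model of $F$. Then $X$ is birational to $(B\times\ov F)/\langle\sigma\rangle$. For $m$ divisible by $p$ consider the forms $\eta=\eta_B\boxtimes\eta_F$, where $\eta_B$ is the pullback of a section of $m(K_{\PP^k}+\frac1p\Theta)$ and $\eta_F\in H^0(mK_{\ov F})^\sigma$. They are invariant and regular, and $\eta_B$ vanishes along $\Theta'$ to order at least $m(p-2)$.

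If $I_\nu$ is nontrivial, the center of $\nu$ lies in $\Theta'\times\Fix(\sigma)$. Apply \eqref{eq:lc} to coordinates which include an equation of $\Theta'$ and a coordinate on $\ov F$ vanishing on $\Fix(\sigma)$. We get $\delta_\nu(\eta)\geq(p-1)+1=p$. So all the forms $\eta$ belong to $R(X)$. The divisor $K_{\PP^k}+\frac1p\Theta$ is ample and $R(\ov F)$ is integral over $R(\ov F)^\sigma$. Therefore for sufficiently divisible $m$ these forms define a map with image of dimension $k+\kappa(F)$.
\end{proof}

\section{Non-uniruled varieties}\label{sec:smooth}

\subsection{Products of cubic curves}

Let $\omega=\exp(2\pi i/3)$ and $E=\{u^3+v^3=1\}\subseteq\C^2$. The closure $\ov E\subseteq\PP^2$ is an elliptic curve. For $r,s\in\Z/3$ let $g_{r,s}(u,v)=(\omega^ru,\omega^sv)$. We need three properties of this action.
\begin{enumerate}[(i)]
\item $g_{r,s}$ has a fixed point on $E$ if and only if $r=0$ or $s=0$.
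\item $g_{r,s}$ multiplies the regular form $du/v^2$ on $\ov E$ by $\omega^{r+s}$. In particular, it is a translation of $\ov E$ when $r+s=0$.
\item Over an algebraically closed field of characteristic other than $3$, the space $H^1(E)$ is the sum of the four characters $g_{r,s}\mapsto\omega^{ar+bs}$ with $a,b\neq0$. (Here we fix a primitive cube root of unity $\omega$ in that field.)
\end{enumerate}
Property (iii) holds because $E$ is equivariantly homotopy equivalent to the join $\mu_3*\mu_3$, which is the preimage of $[0,1]$ under the function $u^3$.

\begin{construction}\label{con:cubic}
Let $n\geq3$ and $H=(\Z/3)^n$. For $k=(k_1,\dots,k_n)\in H$ put $k_0=-k_n$. Let $k$ act on the $j$-th factor of $E^n$ by
$$(u_j,v_j)\longmapsto(\omega^{k_j+k_{j-1}}u_j,\ \omega^{-k_j}v_j),\qquad j=1,\dots,n.$$
Define $F_n=E^n/H$. It is a normal affine variety of dimension $n$.
\end{construction}

\begin{proposition}\label{prop:cubic}
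The variety $F_n$ is $\Q$-acyclic, its reduced integral homology is a finite $3$-group, and $\kappa(F_n)=0$. It has at most isolated quotient singularities, and it is smooth if $n$ is even.
\end{proposition}

\begin{proof}
Take coefficients in an algebraically closed field of characteristic other than $3$. By (iii) and the K\"unneth formula, $H^*(E^n)$ is a sum of lines indexed by sequences $(a_j,b_j)_{j=1}^n$, where for each $j$ the elements $a_j,b_j\in\Z/3$ are both zero or both nonzero. Put $a_{n+1}=-a_1$. An element $k\in H$ acts on such a line by $\omega$ raised to the power
$$\sum_{j=1}^n\bigl(a_j(k_j+k_{j-1})-b_jk_j\bigr)=\sum_{j=1}^nk_j(a_j+a_{j+1}-b_j).$$
So the line is invariant if and only if $b_j=a_j+a_{j+1}$ for all $j$. Assume this is the case. If $a_j=0$, then $b_j=0$ and hence $a_{j+1}=0$. Going around the cycle, we see that the $a_j$ are all zero or all nonzero. In the second case $a_j+a_{j+1}=b_j\neq0$ forces $a_{j+1}=a_j$ for every $j$. Then $a_1=a_{n+1}=-a_1$, which is impossible. Thus the only invariant line is $H^0$, and the statements on homology follow.

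Suppose $k\neq0$ has a fixed point on $\ov E{}^n$. If $k_j\neq0$ and $k_{j-1}=0$, then by (ii) $k$ acts on the $j$-th factor as a nontrivial translation, which is impossible. Hence all $k_j$ are nonzero. By (ii) the eigenvalues of $k$ at a fixed point are $\omega^{k_0},\dots,\omega^{k_{n-1}}$. So the fixed points are isolated, and the age is at least $n/3\geq1$. Lemma \ref{lem:age} gives $\kappa(F_n)=\kappa(\ov E{}^n)=0$.

Finally, suppose $k\neq0$ has a fixed point on $E^n$. All $k_j$ are nonzero, so (i) gives $k_{j-1}=-k_j$ for every $j$. Hence $-k_n=k_0=(-1)^nk_n$, and $n$ is odd. For even $n$ the action on $E^n$ is therefore free.
\end{proof}

\begin{proof}[Proof of \ref{thm:main1}(1) and \ref{thm:main2}(1)]
The threefold $F_3$ proves \ref{thm:main2}(1), and $F_4$ proves \ref{thm:main1}(1) for $n=4$. The automorphism $g_{1,0}\times\mathrm{id}\times\mathrm{id}\times\mathrm{id}$ of $E^4$ commutes with $H$. It has fixed points, so it does not belong to $H$. It induces an automorphism of $F_4$ of order $3$ with a fixed point, and Lemma \ref{lem:twist} gives the examples for $n>4$.
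\end{proof}

\subsection{A $\Q$-homology plane and its cyclic cover}

To reach general type we replace the cubic curve by a cover of a suitable surface.

\begin{construction}\label{con:plane}
Let $Q\subseteq\PP^2$ be a smooth conic and let $L_1,L_2,L_3$ be distinct lines tangent to it. Denote their equations by $q,l_1,l_2,l_3$, and put
$$g=q\,l_1^{-10}\,l_2^2\,l_3^6\in\C(\PP^2).$$
For a prime divisor $D$ over $\PP^2$ let $\gamma(D)\in\Z/11$ be the class of $\ord_Dg$.

Blow up each point $L_i\cap Q$ twice, so that the total transform of $Q+L_1+L_2+L_3$ becomes an snc-divisor $D_0$ on a surface $\ov W_0$. Let $A_i$ and $B_i$ be the first and the second exceptional curve over $L_i\cap Q$. We keep the same names for proper transforms. The curve $B_i$ meets $A_i$, $L_i$ and $Q$.

Next we make subdivisional blowups over the three points $L_i\cap L_j$. Over each of them we stop at the curve $\Gamma_{ij}$ along which the local equations of $L_i$ and $L_j$ vanish to the following orders:
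$$\Gamma_{12}\colon(1,5),\qquad\Gamma_{23}\colon(2,3),\qquad\Gamma_{31}\colon(1,5).$$
Call the resulting surface $\ov W$. Let $D$ be the reduced total transform of $D_0$ with the three curves $\Gamma_{ij}$ omitted, and put $W=\ov W\setminus D$. Let $V$ be the normalization of $W$ in $\C(W)(g^{1/11})$. The Galois group $T=\Z/11$ acts on $V$.
\end{construction}

\begin{lemma}\label{lem:plane}
The surface $V$ is smooth and affine, $T$ acts on it freely, $\chi(V)=11$, and $H^i(V)=0$ for odd $i$.
\end{lemma}

\begin{proof}
The surface $W$ is the disjoint union of $W^\circ=\PP^2\setminus(Q\cup L_1\cup L_2\cup L_3)$ and three curves $\Gamma_{ij}\setminus D\cong\C^*$. The four plane curves meet in six points, so $\chi(W)=\chi(W^\circ)=3-(8-6)=1$.

The group $H_1(W^\circ,\Z)$ is generated by the meridians $\lambda_1,\lambda_2,\lambda_3,\lambda_Q$ subject to the relation $\lambda_1+\lambda_2+\lambda_3+2\lambda_Q=0$. To get $H_1(W,\Z)$ we divide by the meridians of the $\Gamma_{ij}$, which are $\lambda_1+5\lambda_2$, $2\lambda_2+3\lambda_3$ and $\lambda_3+5\lambda_1$. Hence
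$$|H_1(W,\Z)|=2\det\begin{pmatrix}1&5&0\\0&2&3\\5&0&1\end{pmatrix}=154=2\cdot7\cdot11.$$
The divisor $D$ is connected, because each $L_i$ is joined to $Q$ by $B_i$. Thus $H_3(W)=H^1(\ov W,D)=0$, and $\chi(W)=1$ gives $b_2(W)=0$. So $W$ is a smooth $\Q$-acyclic surface. Such surfaces are affine by a theorem of Fujita \cite[2.4]{Fu}.

We have $\gamma(L_1)=1$, $\gamma(L_2)=2$ and $\gamma(L_3)=6$. Therefore $\gamma(\Gamma_{12})=1+10$, $\gamma(\Gamma_{23})=4+18$ and $\gamma(\Gamma_{31})=6+5$ all vanish in $\Z/11$. So $V\to W$ is a connected \'etale cover of degree $11$. In particular $V$ is smooth and affine, $b_3(V)=0$ and $\chi(V)=11$.

Let $\pi'=\pi_1(V)$ and $P=\pi_1(W)/[\pi',\pi']\pi'^{11}$. This is a finite $11$-group of order $11\cdot|H_1(V,\F_{11})|$. Its abelianization is a quotient of $H_1(W,\Z)$, so it has order $11$. A finite $p$-group with cyclic abelianization is cyclic, so $|P|=11$. Thus $H_1(V,\F_{11})=0$, and $b_1(V)=0$.
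\end{proof}

The exponents in the definition of $g$ were chosen for the sake of the next lemma.

\begin{lemma}\label{lem:sum}
Let $r\geq1$ and $N=\{t\in T^r:\sum t_i=0\}$. Then $V^r/N$ is of general type.
\end{lemma}

\begin{proof}
The function field of $V^r/N$ is obtained from that of $\ov W_0^{\,r}$ by adjoining an $11$-th root of $G=g(w_1)\cdots g(w_r)$.

Put $\Delta=\frac23(Q+L_1+L_2+L_3)$ on $\PP^2$. The divisor $K_{\PP^2}+\Delta$ has degree $\frac13$, so it is ample. Write its pullback to $\ov W_0$ as $K_{\ov W_0}+\sum(1-b(C))\,C$, where $C$ runs through the components of $D_0$. The numbers $b$ and $\gamma$ are as follows.
$$\begin{array}{c|c|ccc|ccc|ccc}
C&Q&L_1&L_2&L_3&B_1&B_2&B_3&A_1&A_2&A_3\\ \hline
b(C)&\frac13&\frac13&\frac13&\frac13&\frac13&\frac13&\frac13&\frac23&\frac23&\frac23\\[2pt]
\gamma(C)&1&1&2&6&4&6&3&2&3&7
\end{array}$$
Indeed, $b(A_i)=2-\frac43$ and $b(B_i)=3-\frac83$, while $\gamma(A_i)=\gamma(L_i)+1$ and $\gamma(B_i)=2\gamma(A_i)$.

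We claim that for any nonempty finite list $C_1,\dots,C_s$ of components of $D_0$, with repetitions allowed,
\begin{equation}\label{eq:list}
\sum\gamma(C_i)=0\quad\Longrightarrow\quad\sum b(C_i)\geq1 .
\end{equation}
A list with $\sum b(C_i)<1$ consists of one component, or of two components with $b=\frac13$. No value of $\gamma$ in the table is zero, and no two elements of $\{1,2,3,4,6\}$, equal or not, add up to $0$ modulo $11$. This proves the claim.

The pullbacks of $D_0$ by the $r$ projections form an snc-divisor on $\ov W_0^{\,r}$, which contains the zeros and poles of $G$. Each of its components $C$ inherits the numbers $b(C)$ and $\gamma(C)$. For $m$ divisible by $3$, let $\eta$ be a nonzero section of $m\bigl(K+\sum(1-b(C))C\bigr)$ on $\ov W_0^{\,r}$, viewed as a rational $m$-canonical form. We show that $\eta\in R(V^r/N)$.

Let $\nu$ be a valuation of $\C(\ov W_0^{\,r})$. Its ramification index $e$ in $V^r/N$ is $1$ if $11$ divides $\nu(G)$, and $11$ otherwise. By \eqref{eq:hurwitz} we need $e\,\delta_\nu(\eta)\geq1$. If $\nu(C)=0$ for all $C$, then $\eta$ is regular at the generic point of the center of $\nu$, and $\delta_\nu(\eta)\geq1$. Otherwise \eqref{eq:lc} gives
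$$\delta_\nu(\eta)\geq\sum_C\nu(C)\,b(C)\geq\tfrac13 ,$$
which is enough when $e=11$. When $e=1$ we have $\sum\nu(C)\gamma(C)=0$ in $\Z/11$, so the above sum is at least $1$ by \eqref{eq:list}.

The divisor $K+\sum(1-b(C))C$ is the pullback of an ample $\Q$-divisor on $(\PP^2)^r$. So for large $m$ the forms $\eta$ define a generically finite map of $V^r/N$.
\end{proof}

\subsection{A variety of general type}

\begin{construction}\label{con:general}
Index the factors of $V^{11}$ by $i\in\Z/11$. The wreath product $T^{11}\rtimes\Z/11$ acts on $V^{11}$ by
$$(t;j)\cdot(x_i)_i=(t_i\cdot x_{i-j})_i .$$
Let $H$ be the kernel of the homomorphism $(t;j)\mapsto j-\sum t_i\in\Z/11$. It has order $11^{11}$. Define $X=V^{11}/H$.
\end{construction}

\begin{proposition}\label{prop:general}
The variety $X$ is smooth, affine, $\Q$-acyclic and of general type. Its dimension is $22$.
\end{proposition}

\begin{proof}
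Suppose $(t;j)\in H$ fixes a point $(x_i)$, so that $x_i=t_i\cdot x_{i-j}$ for all $i$. If $j\neq0$, then $i\mapsto i-j$ is an $11$-cycle, and composing these equalities gives $x_0=(\sum t_i)\cdot x_0$. This is impossible, because $\sum t_i=j\neq0$ and $T$ acts freely on $V$. So $j=0$, and then $t=0$. Thus $H$ acts freely, and $X$ is smooth and affine.

By Lemma \ref{lem:plane} we have $\chi(X)=11^{11}/|H|=1$. By the same lemma $V^{11}$ has no cohomology in odd degrees, hence neither has $X$. So the Betti numbers of $X$ add up to $1$, and $X$ is $\Q$-acyclic.

Let $\ov V$ be a $T$-equivariant smooth projective model of $V$. The normal subgroup $N\subseteq H$ given by $j=0$ is the group of Lemma \ref{lem:sum} for $r=11$. At a fixed point on $\ov V{}^{11}$, an element $h\in H\setminus N$ permutes cyclically the eleven summands of the cotangent space. So if $\lambda$ is an eigenvalue of $h^{11}$ on one summand, then all $11$-th roots of $\lambda$ are eigenvalues of $h$. The age of $h$ is therefore at least $\frac1{11}(0+1+\dots+10)=5$. Lemmas \ref{lem:age} and \ref{lem:sum} give $\kappa(X)=\kappa(V^{11}/N)=22$.
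\end{proof}

\begin{proof}[Proof of \ref{thm:main1}(2)]
For $n=22$ take $X$. The shift $(0;1)$ normalizes $H$, does not belong to $H$, and fixes the diagonal of $V^{11}$. It induces an automorphism of $X$ of order $11$ with a fixed point. For $n>22$ apply Lemma \ref{lem:twist}.
\end{proof}

\begin{remark}
The fundamental groups of $F_4$ and $X$ map onto nontrivial $p$-groups, so neither variety is $\Z$-acyclic.
\end{remark}

\section{An irrational threefold}\label{sec:threefold}

\begin{construction}\label{con:threefold}
Put $g=t^2+x+x^{-1}$ and $P=x^2g(g-1)\in\C[x,t]$. Let $\wt Y\subseteq\C^5$ be given by the equations
$$s^2=xP(x,t),\qquad u^2-xv^2=1 .$$
Let $\iota(x,t,s,u,v)=(x,t,-s,-u,-v)$, and define $Y=\wt Y/\langle\iota\rangle$.
\end{construction}

\begin{lemma}\label{lem:threefold}
$Y$ is a smooth affine $\Q$-acyclic threefold.
\end{lemma}

\begin{proof}
We have $P(0,t)=1$, and the only critical values of $g$ on $\{x\neq0\}$ are $\pm2$. So $xP=0$ is a smooth reduced curve, and $s^2=xP$ is a smooth irreducible surface. The variety $\wt Y$ is smooth over this surface, with irreducible general fiber. The involution $\iota$ has no fixed points, as $(u,v)\neq(0,0)$. Thus $Y$ is a smooth affine threefold.

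Let $Y^\circ=\{x\neq0\}\subseteq Y$. Introducing $\xi=\sqrt x$ and $z=u+\xi v$, we get $Y^\circ=(S\times\C^*)/\langle\iota,\tau\rangle$, where $S=\{(\xi,t,s):\xi\neq0,\ s^2=\xi^2P(\xi^2,t)\}$ and
$$\iota(\xi,t,s,z)=(\xi,t,-s,-z),\qquad\tau(\xi,t,s,z)=(-\xi,t,s,z^{-1}).$$
The map $z\mapsto-z$ acts trivially on $H^*(\C^*)$, and $S/\iota=\C^*\times\C^1$. So the $\iota$-invariant cohomology of $S\times\C^*$ is the exterior algebra on the classes of $d\xi/\xi$ and $dz/z$. The involution $\tau$ fixes the first class and changes the sign of the second. Hence $H^*(Y^\circ,\C)$ has the basis $1,\ dx/x$.

The complement $Y\setminus Y^\circ$ is isomorphic to $\C^2$, with coordinates $t,v$ on the sheet $u=1$. The residue of $dx/x$ along it is nonzero. The Gysin sequence now shows that $Y$ is $\Q$-acyclic.
\end{proof}

Let $K$ be a function field over $\C$. For $a,b\in K^*$ we denote by $(a,b)\in\Br(K)$ the class of the corresponding quaternion algebra. Its residue at a discrete valuation $\nu$ trivial on $\C$ is the square class of $a^{\nu(b)}b^{-\nu(a)}$ in the residue field. The classes in $\Br(K)$ with all residues trivial form the unramified Brauer group. It does not change under purely transcendental extensions, and so it vanishes for stably rational varieties \cite{CTO}.

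\begin{proposition}\label{prop:brauer}
The unramified Brauer group of $\C(Y)$ is nonzero.
\end{proposition}

\begin{proof}
Let $K=\C(x,t)$. The field $\C(Y)$ is generated over $K$ by $w_1=us$ and $w_2=vs$, which satisfy $w_1^2-xw_2^2=xP$. So it is the function field of a conic over $K$. As $(x,x)=(x,-1)=0$, the class of this conic is
$$(x,xP)=\alpha_0+\alpha_1,\qquad\text{where }\alpha_\lambda=(x,g-\lambda).$$
By Witt's theorem (see \cite[5.4]{GSz}), this class generates the kernel of $\Br K\to\Br\C(Y)$.

For $\lambda\in\{0,1\}$, the residue of $\alpha_\lambda$ along the curve $g=\lambda$ is the class of $x$ in the field $\C(x)(\sqrt{\lambda-x-x^{-1}})$. It is nontrivial, because neither $x$ nor $x^2-\lambda x+1$ is a square in $\C(x)$. Thus $\alpha_0$ and $\alpha_1$ are both nonzero. They have the same image $\alpha\in\Br\C(Y)$, and $\alpha\neq0$.

To prove that $\alpha$ is unramified, it is enough to show that at each discrete valuation $\nu$ of $K$ trivial on $\C$, at least one of $\alpha_0,\alpha_1$ has trivial residue. The substitution $x\mapsto x^{-1}$ preserves $g$ and both classes, so we may assume that $\nu(x)\geq0$.

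Suppose $\nu(g)<0$. Then $g=(t^2+x^{-1})(1+\varepsilon)$ with $\nu(\varepsilon)>0$. The class $(x,t^2+x^{-1})$ vanishes, because $t^2+x^{-1}$ is a norm from $K(\sqrt{-x^{-1}})=K(\sqrt x)$. The class $(x,1+\varepsilon)$ has trivial residue. Hence so has $\alpha_0$.

Suppose $\nu(g)\geq0$. If $\nu(x)>0$, then $2\nu(t)=-\nu(x)$, so in any case $\nu(x)$ is even. For at least one $\lambda\in\{0,1\}$ we have $\nu(g-\lambda)=0$, and for this $\lambda$ the residue of $\alpha_\lambda$ is trivial.
\end{proof}

\begin{proof}[Proof of \ref{thm:main1}(3)]
Take $Y\times\C^{n-3}$ and apply \ref{lem:threefold} and \ref{prop:brauer}.
\end{proof}

\section{A contractible variety}\label{sec:contractible}

To kill integral homology we use two primes, each of which takes care of the torsion at the other. The support of a vector is the set of positions of its nonzero coordinates.

\begin{lemma}\label{lem:codes}
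For some $n$ there are linear subspaces $M_2\subseteq\F_2^n$ and $M_5\subseteq\F_5^n$ with the following properties.
\begin{enumerate}[(a)]
\item If $\chi\in M_2$ and $\psi\in M_5$ are nonzero, then neither of the sets $\Supp\chi$, $\Supp\psi$ contains the other.
\item Each nonzero vector of $M_2^\perp$ or of $M_5^\perp$ has at least $10$ nonzero coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=30d$. For $p=2,5$ let $M_p$ be the image of a uniformly random linear map $\F_p^d\to\F_p^n$, the two maps being independent. Fix nonzero vectors in $\F_2^d$ and $\F_5^d$. Their images $\chi,\psi$ are independent and uniformly distributed. So $\Supp\chi\subseteq\Supp\psi$ with probability $0.9^n$, and $\Supp\psi\subseteq\Supp\chi$ with probability $0.6^n$. Hence (a) fails with probability at most $2\cdot10^d\cdot0.9^{30d}<2\cdot2^{-d}$.

A fixed nonzero vector lies in $M_p^\perp$ with probability $p^{-d}$. So (b) fails with probability at most $2(5n)^{10}\,2^{-d}$. Both bounds tend to $0$ as $d\to\infty$.
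\end{proof}

\begin{construction}\label{con:contractible}
Let $U=\{u^2+v^5=1\}\subseteq\C^2$, with $\mu_2$ acting on $u$ and $\mu_5$ acting on $v$. For $p=2,5$ identify $\F_p^n$ with the character group of $\mu_p^n$, and let $H_p\subseteq\mu_p^n$ be the annihilator of $M_p$. Put $H=H_2\times H_5$ and $Z=U^n/H$. This is a normal affine variety with abelian quotient singularities.
\end{construction}

\begin{proof}[Proof of \ref{thm:main2}(2)]
We show that $Z$ is of general type, $\Z$-acyclic and simply connected. It is then contractible by the theorems of Hurewicz and Whitehead.

\emph{General type.} The smooth completion $\ov U$ has genus $2$. By \ref{lem:codes}(b), a nontrivial element of $H$ acts nontrivially on at least $10$ factors of $\ov U{}^n$. At a fixed point each of these factors contributes at least $\frac1{10}$ to the age. By Lemma \ref{lem:age}, $\kappa(Z)=n$.

\emph{Homology.} Let $k$ be an algebraically closed field of any characteristic. Write $\{2,5\}=\{p,q\}$ with $p$ invertible in $k$. Then $H^*(Z,k)$ is the sum of the eigenspaces $H^*(U^n/H_q,k)_\chi$ for the action of $\mu_p^n$, where $\chi$ runs through $M_p$. Fix $\chi\in M_p$ and put $I=\Supp\chi$, $J=\{1,\dots,n\}\setminus I$. Since $\chi$ is trivial on $\mu_p^J$, the $\chi$-eigenspace does not change when we divide by this group, that is, when we pass to
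$$Z_I=\bigl(U^I\times(U/\mu_p)^J\bigr)/H_q .$$
The curve $U/\mu_p$ is an affine line on which $\mu_q$ acts linearly. Contracting these lines to their origins gives a $\mu_p^I$-equivariant deformation retraction of $Z_I$ onto $U^I/H_q'$, where $H_q'$ is the image of $H_q$ in $\mu_q^I$.

By \ref{lem:codes}(a), no nonzero vector of $M_q$ has support in $I$. This means that $H_q'=\mu_q^I$. So $U^I/H_q'=(U/\mu_q)^I$ is an affine space, and $Z_I$ is contractible. Thus the eigenspace is zero for $\chi\neq0$, and it is $H^0$ for $\chi=0$. As $k$ was arbitrary, $Z$ is $\Z$-acyclic.

\emph{Fundamental group.} The lifts of $\mu_2\times\mu_5$ to the universal cover $\wt U$ of $U$ form the group $\Gamma=\langle a,b\mid a^2,b^5\rangle$. This is the fundamental group of the orbifold $U/(\mu_2\times\mu_5)$, an affine line with two cone points. The elements $a$ and $b$ have fixed points on $\wt U$, and $\Gamma/[\Gamma,\Gamma]=\mu_2\times\mu_5$. Let $\Lambda\subseteq\Gamma^n$ be the preimage of $H$, so that $Z=\wt U^n/\Lambda$. By Armstrong's theorem \cite{Ar}, $\pi_1(Z)=\Lambda/\Lambda_0$, where $\Lambda_0$ is generated by the elements of $\Lambda$ having a fixed point. The subgroup $\Lambda_0$ is normal in $\Gamma^n$.

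Each element of $H_2$ has a lift with all coordinates in $\langle a\rangle$, and each element of $H_5$ has a lift with all coordinates in $\langle b\rangle$. These lifts have fixed points, so $\Lambda_0$ maps onto $H$. It remains to show that $\Lambda_0$ contains $[\Gamma,\Gamma]^n$.

Fix an index $i$. By \ref{lem:codes}(b) some vector of $M_5$ has nonzero $i$-th coordinate, so by \ref{lem:codes}(a) the $i$-th basis vector is not in $M_2$. Hence some $h\in H_2$ has nontrivial $i$-th coordinate. Let $\wt h\in\Lambda_0$ be its lift as above. The commutator of $\wt h$ with an element $c$ of the $i$-th factor of $\Gamma^n$ lies in $\Lambda_0$, and it equals $[a,c]$ placed in that factor. Since $[a,b]$ normally generates $[\Gamma,\Gamma]$, the group $\Lambda_0$ contains the $i$-th copy of $[\Gamma,\Gamma]$. Thus $\Lambda_0=\Lambda$, and $Z$ is simply connected.
\end{proof}

\end{document}
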